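# Localization and Its Breakdown on Radial Trees with Arbitrary Disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the almost sure spectral type of radial metric trees whose branching numbers, edge lengths, and vertex couplings have an arbitrary nondegenerate i.i.d. law. If an explicit integral is finite, the spectrum is pure point; otherwise its positive part is purely singular continuous. Under a logarithmic moment condition on the lengths alone, we prove exponential dynamical localization at the optimal rate. On discrete radial trees, and for the Anderson model on $\mathbb Z$, we prove localization without any moment assumption.

## 1. Introduction

### 1.1. Statement of the Main Results

Damanik, Fillman, and Sukhtaiev [DFS] proved localization on random radial trees when all parameters are bounded and the edge lengths are bounded away from zero. We remove these restrictions and find exactly when localization survives.

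Let $\Gamma$ be a rooted metric tree whose root has degree one. Every edge of generation $j\ge1$ has length $\ell_j$ and ends at a vertex with $b_j$ children. The operator $\mathbb H$ acts as $-d^2/dt^2$ on its maximal domain in $L^2(\Gamma)$, subject to the following conditions. Functions are continuous and vanish at the root. At a vertex $v$ of generation $j$, the derivatives along the edges, taken away from $v$, sum to $q_jf(v)$. We write $\chi_x$ for the indicator of the edges of generation $x$, and $\chi_{>x}=\sum_{y>x}\chi_y$.

**Hypothesis 1.1.** The vectors $\omega_j=(b_j,\ell_j,q_j)\in\{2,3,\dots\}\times(0,\infty)\times\mathbb R$ are i.i.d. and not almost surely constant. Their components may be dependent.

The transfer matrices are
$$
A_j(E)=\begin{pmatrix}\sqrt{b_j}&0\\ q_j/\sqrt{b_j}&1/\sqrt{b_j}\end{pmatrix}F_{\ell_j}(E),\qquad
F_\ell(E)=\begin{pmatrix}\cos \ell\sqrt E&E^{-1/2}\sin\ell\sqrt E\\-\sqrt E\sin\ell\sqrt E&\cos\ell\sqrt E\end{pmatrix}.
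$$
Put $M_{i,j}=A_j\cdots A_{i+1}$ and
$$L(E)=\lim_{n\to\infty}\tfrac1n\mathbb E\log\|M_{0,n}(E)\|\in[0,\infty].$$

Let $\mathfrak D$ be the set of real $E$ for which some probability measure on $\mathbb{RP}^1$ is almost surely invariant under $A_1(E)$. If $\ell_1$ is unbounded, we add $0$ to $\mathfrak D$. A noncompact, strongly irreducible group has no such invariant measure [F]. Hence [DFS, Theorem 3.5], applied to two points of the support, shows that $\mathfrak D$ is discrete.

Finally, set
$$
\lambda=\log(2+\ell_1),\qquad \mathfrak m(y)=\mathbb E\min\{\log(b_1+|q_1|),y\},\qquad \mathcal J=\mathbb E\,\frac{\lambda}{\mathfrak m(\lambda)} .
$$

**Theorem 1.2.** *Assume Hypothesis 1.1. Almost surely, $\mathbb H$ is self-adjoint and the following hold.*

1. *If $\mathcal J<\infty$, then $\mathbb H$ has pure point spectrum.*
2. *If $\mathcal J=\infty$, then $[0,\infty)\subset\sigma(\mathbb H)$. The spectrum is pure point in $(-\infty,0]$ and purely singular continuous in $(0,\infty)$.*
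3. *Every eigenfunction $f$ with eigenvalue $E\notin\mathfrak D$ satisfies*
$$\lim_{x\to\infty}\tfrac1x\log\|\chi_{>x}f\|=-L(E)\in[-\infty,0).$$

**Theorem 1.3.** *Assume Hypothesis 1.1, let $I\subset\mathbb R\setminus\mathfrak D$ be a compact interval, and suppose that one of the following holds:*

- *(a) $\mathbb E\lambda^6<\infty$;*
- *(b) $\mathbb E\lambda<\infty$ and $\mathbb E\log(b_1+|q_1|)<\infty$;*
- *(c) $I\subset(-\infty,0)$.*

*Then almost surely, for every $\gamma<\inf_IL$ and every $y$, there is $C$ such that*
$$
\sup_{|g|\le1}\|\chi_x\,g(\mathbb H)\chi_I(\mathbb H)\,\chi_y\|\le Ce^{-\gamma x},\qquad x\ge1, \tag{1.1}
$$
*where $g$ ranges over Borel functions. In cases (a) and (b),*
$$\sup_t\|\operatorname{dist}(\cdot,\mathrm{root})^p\,e^{-it\mathbb H}\chi_I(\mathbb H)\psi\|<\infty$$
*for all $p>0$ and all compactly supported $\psi\in L^2(\Gamma)$.*

Thus the random branching and random Kirchhoff models of [DFS] are localized for *every* nondegenerate distribution. The random lengths model is localized, spectrally and dynamically, *if and only if* $\mathbb E\log^+\ell_1<\infty$. By Theorem 1.2(3), the rate in (1.1) cannot exceed $L(E)$ at any eigenvalue $E\in I$.

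On discrete radial trees, [DFS] considers
$$
(\mathbb Af)(v)=-\sum_{w\sim v}p(v,w)f(w),\qquad (\mathbb Sf)(v)=\sum_{w\sim v}\big(q(v)f(v)-f(w)\big).
$$
For $\mathbb A$, the pairs $(b_j,p_j)$ are i.i.d., with $p_j>0$ and $p_j\sqrt{b_j}$ nonconstant. For $\mathbb S$, the pairs $(b_j,q_j)$ are i.i.d. and nonconstant. Both operators reduce to Jacobi matrices
$$(Ju)_j=a_ju_{j+1}+a_{j-1}u_{j-1}+V_ju_j.$$
We take closures from finitely supported functions, and $L$ denotes the corresponding Lyapunov exponent.

**Theorem 1.4.** *Let $(a_j,V_j)\in(0,\infty)\times\mathbb R$ be i.i.d. with an arbitrary nondegenerate law, and let $J$ act in $\ell^2(\mathbb Z_+)$ or $\ell^2(\mathbb Z)$. There is a set $\mathcal D$ with at most one point, empty if $a_j$ is constant, such that $L>0$ off $\mathcal D$ and the following holds almost surely.*

*The operator $J$ has pure point spectrum, and each eigenfunction with eigenvalue $E\notin\mathcal D$ decays at the exact rate $L(E)\in(0,\infty]$. For every compact interval $I\subset\mathbb R\setminus\mathcal D$, $\gamma<\inf_IL$, and $\delta>0$, there is $C$ with*
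$$
\sup_{|g|\le1}|\langle\delta_x,g(J)\chi_I(J)\delta_y\rangle|\le Ce^{\delta|y|}e^{-\gamma|x-y|}\quad\text{for all }x,y .
$$
*With no bounds on their parameters, $\mathbb A$ and $\mathbb S$ satisfy Theorem 1.2(1), (3) and (1.1), with $\mathcal D$ in place of $\mathfrak D$ and $\chi_x$ the indicator of generation $x$.*

**Remark 1.5.** The classification of spectral types is complete. The dynamical statement on metric trees leaves one case open: at positive energies, if $\mathcal J<\infty$ but neither (a) nor (b) holds, we prove only Theorem 1.2. The exponent $6$ comes from the method. As in [DFS], we make no dynamical claim at the exceptional energies.

### 1.2. Background

Hislop and Post [HP] proved localization on radial metric trees with absolutely continuous disorder. Bounded singular disorder was treated in [DFS], and general bounded point interactions in [DFHKS].

For the Anderson model on $\mathbb Z$ with a singular law, Carmona, Klein, and Martinelli [CKM] assumed $\mathbb E|V_0|^\eta<\infty$ for some $\eta>0$. Single-scale proofs for bounded laws appear in [B+, JZ]. Macera and Sodin [MS] obtained the sharp decay rate of the eigenfunction correlator under a fractional moment condition. The weakest hypothesis we know of is due to Hurtado [Hur], who requires a logarithmic moment of sufficiently high order. Theorem 1.4 requires no moment, and includes the case $L\equiv\infty$.

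Cranston, Molchanov, and Squartini [CMS] studied particular heavy-tailed models for almost every boundary condition, and observed that very long gaps can produce singular continuous spectrum. For deterministic sparse trees, see [BF]. We exclude eigenvalues by the argument of Simon and Stolz [SS].

Our proof avoids exponential large deviation and Wegner estimates, which heavy tails can destroy. The obstruction is a pair of very large parameters close to each other. This event does not depend on the energy, and on the appropriate scale it is rare whatever the distribution. Once it is excluded, a small-angle estimate that is uniform over all scales (Lemma 3.1) gives very small failure probabilities at each energy.

We borrow several ideas. Lemma 3.1 rests on Furstenberg's $L^2$ method [F], used in spectral theory in [SVW]; see [GKM] for related regularity estimates and [Gou] for other moment-free bounds. The endpoint argument in Step 1 of Theorem 3.4 is from [MS]. Lemma 2.2 is a variant of the Jitomirskaya–Last inequality [JL]. The integral $\mathcal J$ comes from the theory of perpetuities [Eri, GM].

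Section 2 contains the deterministic estimates, Section 3 treats the half-line, and Section 4 returns to metric trees. Section 5 covers the discrete models.

# Part 1. Metric Trees

## 2. Deterministic Half-Line Operators

### 2.1. Reduction to the Half-Line

Let $t_j=\ell_1+\dots+\ell_j$. Let $H^{(i)}$ be the maximal operator $-d^2/dt^2$ in $L^2(t_i,\infty)$ with $u(t_i^+)=0$ and
$$
u(t_j^+)=\sqrt{b_j}\,u(t_j^-),\qquad \sqrt{b_j}\,u'(t_j^+)=u'(t_j^-)+q_ju(t_j^-),\qquad j>i .
$$
The operator $\mathbb H$ is unitarily equivalent to a direct sum in which each $H^{(i)}$, $i\ge0$, occurs a finite, positive number of times. The equivalence commutes with multiplication by radial functions; see [NS] and [DFS, Section 2.1]. Its construction uses only radial symmetry and local finiteness.

Put $H=H^{(0)}$. On the half-line, $\chi_j$ is the indicator of $(t_{j-1},t_j)$. A *solution* at energy $E$ solves $-u''=Eu$ with the vertex conditions above. Its data $\mathbf u_j=(u(t_j^+),u'(t_j^+))^\top$ obey $\mathbf u_j=A_j(E)\mathbf u_{j-1}$.

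Fix $\ell_0>0$ with $\mathbb P(\ell_1\ge\ell_0)\ge1/2$, and call $j$ *long* if $\ell_j\ge\ell_0$. Locally uniformly in $E\in\mathbb C$,
$$
\|\chi_ju\|\ge c\|\mathbf u_{j-1}\|\quad\text{for long }j. \tag{2.1}
$$
Almost surely there are infinitely many long indices, so two $L^2$ solutions have zero Wronskian. Hence each $H^{(i)}$ is in the limit point case and is self-adjoint.

Let $u_E$ be the solution with $\mathbf u_0=(0,1)^\top$. Weyl theory provides a measure $\rho$ such that $\varphi\mapsto\int\varphi u_E$ extends to a unitary map onto $L^2(\rho)$ that diagonalizes $H$. The Weyl function satisfies $\operatorname{Im}m(z)=\int\operatorname{Im}(E-z)^{-1}d\rho(E)$.

Throughout, $I$ is a compact interval, with $0\notin I$ if $\ell_1$ is unbounded. Constants may depend on $I$ and on the law of $\omega_1$. We have
$$
\int_I\|\mathbf u_{j-1}(E)\|^2\,d\rho(E)\le C\quad\text{for long }j. \tag{2.2}
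$$
Indeed, for a small fixed $\delta\le\ell_0$, the integrals of $u_E$ against $1$ and $t-t_{j-1}$ over $(t_{j-1},t_{j-1}+\delta)$ control $\mathbf u_{j-1}$, uniformly for $E\in I$. Parseval's identity then gives (2.2).

With $C_I$ a large constant, define
$$
(X_j,\hat\ell_j)=\begin{cases}\big(C_I(\log(b_j+|q_j|)+\ell_j),\ 1\big),& I\subset(-\infty,0),\\ \big(C_I\log(b_j+|q_j|),\ \ell_j\big),&\text{otherwise.}\end{cases}
$$
Then $X_j\ge1$, and there are $c_0\in(0,1]$ and $C_0$ such that, for $E\in I$,
$$
c_0X_j-C_0\le\log\|A_j(E)\|\le X_j, \tag{2.3}
$$
$$
\|\chi_ju\|\le\hat\ell_j^{1/2}\,C\big(\|\mathbf u_{j-1}\|+\|\mathbf u_j\|\big). \tag{2.4}
$$
In the second case of the definition, both follow from the uniform boundedness of $F_t(E)^{\pm1}$ along the edges. For $E=-\kappa^2<0$, the entry $(A_j)_{11}$ equals $\sqrt{b_j}\cosh\kappa\ell_j$, and $|(A_j)_{11}(A_j)_{21}|\ge|q_j|-\kappa$. This gives the lower bound in (2.3), and the maximum principle gives (2.4). We write $S_j=X_1+\dots+X_j$.

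### 2.2. Finite Boxes and Weyl Functions

For integers $\alpha<\beta$, the *box* $[\alpha,\beta]$ carries the parameters $\omega_j$, $\alpha<j\le\beta$. Let $\psi^\pm$ be the solutions with $\boldsymbol\psi^-_\alpha=\boldsymbol\psi^+_\beta=(0,1)^\top$, and put
$$
s_x(E)=\frac{|\det(\boldsymbol\psi^-_x,\boldsymbol\psi^+_x)|}{\|\boldsymbol\psi^-_x\|\,\|\boldsymbol\psi^+_x\|},\qquad\alpha\le x\le\beta .
$$
The numerator does not depend on $x$.

**Lemma 2.1.** *For $t>0$, each of the sets $\{E\in I:\|\boldsymbol\psi_x^\pm\|_\infty\le t\}$ and $\{E\in I:s_x\le t\}$ is a union of at most $C\sum_{\alpha<j\le\beta}(1+\hat\ell_j)$ closed intervals, possibly degenerate.*

*Proof.* Consider a sub-box with separated self-adjoint boundary conditions. Imposing Dirichlet conditions at all vertices changes its resolvent by rank at most $2(\beta-\alpha)$. So it has at most $C\sum(1+\hat\ell_j)$ eigenvalues in $I$.

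A nonconstant coordinate $P(E)$ of $\boldsymbol\psi_x^\pm$ is real entire of order at most $1/2$, and its zeros are the eigenvalues of such a problem. By Hadamard factorization, $\log|P|$ is concave between consecutive zeros. This bounds the number of components of $\{|P|\le t\}$, and hence of the intersection of two such sets.

Next,
$$
\det(\boldsymbol\psi^-_x,\partial_E\boldsymbol\psi^-_x)=-\int_{t_\alpha}^{t_x}(\psi^-)^2,\qquad \det(\boldsymbol\psi^+_x,\partial_E\boldsymbol\psi^+_x)=\int_{t_x}^{t_\beta}(\psi^+)^2 .
$$
Thus the angle between $\boldsymbol\psi_x^-$ and $\boldsymbol\psi_x^+$ is strictly monotone in $E$. It lies in $\pi\mathbb Z$ exactly at the Dirichlet eigenvalues of the box. Since $s_x$ is the modulus of its sine, the claim follows. ∎

Let $m_\alpha$ be the Weyl function of the Dirichlet problem on $(0,t_\alpha)$. For real solutions $\xi_1,\xi_2$ at $E$ with Wronskian one, let $G_\alpha(E)$ be the square root of their Gram determinant in $L^2(0,t_\alpha)$. It does not depend on the choice of the pair.

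**Lemma 2.2.** *Let $E\in I$.*

1. *If $i<j<\alpha$ and $i+1,j+1$ are long, then $G_\alpha(E)\ge c\|M_{i,j}(E)\|$.*
2. *If $\varrho\,G_\alpha(E)\ge1$, then $\operatorname{Im}m(E+i\varrho)\le C\operatorname{Im}m_\alpha(E+i\varrho)$, with an absolute constant $C$.*

*Proof.* (1) We have
$$2G_\alpha^2=\iint|\xi_1(t)\xi_2(t')-\xi_2(t)\xi_1(t')|^2\,dt\,dt'.$$
For $t=t_i+\tau$ and $t'=t_j+\tau'$ with $\tau,\tau'\in(0,\ell_0)$, the integrand is $|e_1^\top F_{\tau'}M_{i,j}F_\tau^{-1}e_2|^2$. The Gram matrices of $F_{\tau'}^\top e_1$ and $F_\tau^{-1}e_2$ over $(0,\ell_0)$ are uniformly positive definite, which proves (1).

(2) Put $\delta=1/20$. Choose $t\le t_\alpha$ so that the Gram determinant on $(0,t)$ equals $(\delta/\varrho)^2$. We may take $\xi_1,\xi_2$ orthogonal in $L^2(0,t)$, each with squared norm $\delta/\varrho$.

Let $\psi$ be either of the two Weyl solutions at $E+i\varrho$, and write $(\psi,\psi')=y_1(\xi_1,\xi_1')+y_2(\xi_2,\xi_2')$. Then $y=(y_1,y_2)$ is continuous at the vertices, and $\|y'\|\le\varrho(\xi_1^2+\xi_2^2)\|y\|$. By Gronwall's inequality, $\|y-y(0)\|\le(e^{2\delta}-1)\|y(0)\|$ on $(0,t)$. Green's identity gives
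$$
\operatorname{Im}\big(\overline{y_1(0)}\,y_2(0)\big)=\operatorname{Im}\big(\overline{\psi(0)}\psi'(0)\big)\ge\varrho\int_0^t|y_1\xi_1+y_2\xi_2|^2\ge\frac\delta2\|y(0)\|^2 .
$$
So $y_2(0)/y_1(0)$ lies in a fixed compact subset of the upper half-plane. The two Weyl functions are the images of these two ratios under the same real Möbius map. They are therefore at bounded hyperbolic distance, and their imaginary parts are comparable. ∎

## 3. Spectral Analysis of the Random Half-Line Operators

In Sections 3.1–3.4 we assume $I\cap\mathfrak D=\emptyset$.

### 3.1. Small Angles without Moment Assumptions

**Lemma 3.1.** *There is $\theta\in(0,1)$ such that, for all $E\in I$, $k\ge1$, $R\ge2$, and unit vectors $v,w$, the matrix $M=M_{0,k}(E)$ satisfies*
$$
\mathbb E\|M\|^{-2}\le2\theta^k,\qquad \mathbb P\big(\|M\|\le R,\ |\langle w,Mv\rangle|\le R^{-7}\big)\le9\theta^k .
$$
*In particular, $\inf_IL>0$.*

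*Proof.* Let $\pi(A)f=f\circ A^{-1}$, a unitary operator on $L^2(\mathbb R^2)$. We claim that $\mathbb E\|\pi(A_1(E))f-f\|^2$ is bounded away from zero, uniformly over $E\in I$ and unit vectors $f$.

Otherwise, it tends to zero along sequences $E_n\to E$ and $f_n$. Let $\nu_n$ be the image on $\mathbb{RP}^1$ of the measure with density $|f_n|^2$. Then
$$\|A_1(E_n)_*\nu_n-\nu_n\|_{TV}\le2\|\pi(A_1(E_n))f_n-f_n\|.$$
Along a subsequence, the right side tends to zero almost surely and $\nu_n$ converges weakly. The limit is almost surely invariant under $A_1(E)$, contradicting $E\notin\mathfrak D$.

Hence $P=\mathbb E\,\pi(A_1(E))$ satisfies $|\langle Pf,f\rangle|\le\langle P|f|,|f|\rangle\le\theta\|f\|^2$ for some $\theta<1$. Berger's power inequality for the numerical radius [Pea] gives $\|P^k\|\le2\theta^k$. For sets of finite area, this means
$$
\mathbb E\,|M\Sigma\cap\Sigma'|\le2\theta^k\sqrt{|\Sigma||\Sigma'|}. \tag{3.1}
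$$
Taking both sets to be the unit disk proves the first bound, since $M\Sigma\supset\|M\|^{-1}\Sigma$. Jensen's inequality then gives $L\ge\frac12\log(1/\theta)$.

For the second bound, choose orthonormal coordinates in the domain and the range so that $v=e_1$ and $w=e_2$. Put
$$
\Sigma=\{R^2\le|z_1|\le R^3,\ |z_1z_2|\le1\},\qquad\Sigma'=\{1\le|z_1|\le R^5,\ |z_1z_2|\le4\}.
$$
These sets have areas $4\log R$ and $80\log R$. Suppose $\|M\|\le R$ and $|M_{21}|\le R^{-7}$, and let $z'=Mz$ with $z\in\Sigma$. Then $|z_2'|\le1$ and $\|z'\|\ge R$, so $1\le|z_1'|\le R^5$. Moreover,
$$
|z_1'z_2'|\le|M_{11}M_{21}|z_1^2+|1+2M_{12}M_{21}||z_1z_2|+|M_{12}M_{22}|z_2^2\le4 .
$$
Thus $M\Sigma\subset\Sigma'$. By (3.1), this has probability at most $2\sqrt{20}\,\theta^k\le9\theta^k$. ∎

### 3.2. Estimates at a Fixed Energy

We first choose some constants. Fix $0<\gamma<\gamma'<\inf_IL$, and then $\eta>0$ with $(1-3\eta)\gamma'>\gamma$. By Lemma 3.1, there are $k_0$ and $R_0\ge2$ such that, for all $E\in I$ and unit vectors $v,w$,
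$$
\mathbb P\big(\|M_{0,k_0}\|\le R_0,\ |\langle w,M_{0,k_0}v\rangle|>R_0^{-7}\big)\ge1-\eta. \tag{3.2}
$$
Choose an integer $r\ge k_0$ with $(1-3\eta)\gamma'r\ge\gamma r+8\log R_0$, and set
$$\mu_T(E)=\mathbb E\min\{\log\|M_{0,r}(E)\|,T\}.$$
This is continuous in $E$. As $T\to\infty$, it increases to a limit that is at least $rL(E)$, by subadditivity. By compactness, there is $T_0$ with $\mu_T>\gamma'r\ge1$ on $I$ for $T\ge T_0$.

With probability at least $1/2$, the sum $X_2+\dots+X_r$ is below a fixed constant. So (2.3) gives $\mu_T\ge\frac{c_0}2\mathbb E\min\{X_1,T\}-C$. Consequently, for some $C_1$ independent of $T\ge T_0$ and $E\in I$,
$$
\mathbb E\min\{S_r,2T/c_0\}\le C_1\mu_T. \tag{3.3}
$$
Put
$$
c_1=\min\{c_0,\eta/(2C_1)\},\qquad\Lambda(x,y)=\sum_{x<j\le y}(\gamma+c_1X_j).
$$

Fix $\varepsilon\le c_1/400$, a negative power of two. The scale $n$ runs over large powers of two. The multiples of $\varepsilon n$ in $[0,n]$ are called *cut points*, and from now on all boxes have cut points as endpoints. The remaining parameters depend on whether $X_1$ is integrable.

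**Case 1: $\mathbb EX_1<\infty$.** Fix $h\ge1$ with $rh\ge T_0$ and $\mathbb E(X_1-h)^+\le\varepsilon^2/4$. Put
$$k=\lfloor\varepsilon^2n/h\rfloor,\qquad T=rh,\qquad K=20kh .$$
A box is *clean* if $\sum_{\alpha<j\le\beta}(X_j-h)^+\le kh$.

**Case 2: $\mathbb EX_1=\infty$.** Choose $h=h(n)$ with $\mathbb P(X_1>h)\le n^{-3/5}\le\mathbb P(X_1\ge h)$. Put
$$k=\lceil n^{1/6}\rceil,\qquad T=20rkh,\qquad K=n^{7/20}h .$$
Call $j$ a *barrier* if $X_j>h$. A box is *clean* if its barriers are at distance greater than $2k$ from one another and from its endpoints.

Cleanness does not depend on $E$. In either case, call a window $(x-k,x]$ *low* if its $X_j$ sum to at most $2kh$. Every site of a clean box is an endpoint of a low window contained in that box.

A box is *$E$-good* if, for all $\alpha\le x\le y\le\beta$,
$$
\|\boldsymbol\psi^-_y\|\ge e^{\Lambda(x,y)-K}\|\boldsymbol\psi^-_x\|,\qquad s_x\ge e^{-K}. \tag{3.4}
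$$
Since the Wronskian is constant, this implies
$$
\|\boldsymbol\psi^+_x\|\ge e^{\Lambda(x,y)-2K}\|\boldsymbol\psi^+_y\|. \tag{3.5}
$$

**Proposition 3.2.** *There is $c_2>0$ such that, for large $n$, every box, and every $E\in I$,*
$$\mathbb P(\text{the box is clean and not }E\text{-good})\le e^{-c_2k}.$$

*Proof.* Write $Y_j=\log(\|\boldsymbol\psi^-_j\|/\|\boldsymbol\psi^-_{j-1}\|)$, so that $|Y_j|\le\log\|A_j\|\le X_j$.

**Step 1: angles.** For each window $(x-k,x]$ in the box, apply Lemma 3.1 with $M=M_{x-k,x}$, $R=e^{2kh}$, and $v$ the direction of $\boldsymbol\psi^-_{x-k}$. We use two choices of $w$: a unit normal to $\boldsymbol\psi^+_x$, and, if $x<\beta$, a top right singular vector of $A_{x+1}$. In both cases $(v,w)$ is independent of $M$. Outside an event of probability $18n\theta^k$, every low window therefore satisfies
$$
s_{x-k},\,s_x\ge e^{-16kh},\qquad Y_{x+1}\ge\log\|A_{x+1}\|-16kh .
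$$
On a clean box, this proves the second inequality in (3.4). In Case 2, every barrier of a clean box is preceded by a low window, and all other indices have $Y_j\ge-h$. Hence, for large $n$,
$$
Y_j\ge c_0X_j-20kh\quad\text{for all }\alpha<j\le\beta\qquad\text{(Case 2).} \tag{3.6}
$$

**Step 2: truncated increments.** This step does not use cleanness. Starting at $\alpha$, divide the indices into blocks of length $r$. Let $\hat X_i,\hat Y_i$ be the sums of $X_j,Y_j$ over block $i$, and let $Z_i$ be the logarithm of the norm of its transfer matrix. Let $\mathcal F_i$ be generated by the first $i$ blocks. Define
$$
\tau(y)=\max\{-T,\min\{y,T\}\},\qquad W_i=\tau(\hat Y_i)-c_1\min\{\hat X_i,2T/c_0\}-\gamma r .
$$

For $i\ge2$, condition on everything except the last $k_0$ parameters of block $i-1$, and apply (3.2) to those. With conditional probability at least $1-\eta$, we get $\hat Y_i\ge Z_i-8\log R_0$. We always have $|\hat Y_i|\le Z_i$. By (3.3) and the choice of $r$ and $c_1$,
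$$
\mathbb E[W_i\mid\mathcal F_{i-2}]\ge(1-2\eta)\mu_T-8\log R_0-\tfrac\eta2\mu_T-\gamma r\ge\tfrac\eta2\mu_T .
$$
Also $|W_i|\le4T$ and $\mathbb E[|W_i|\mid\mathcal F_{i-2}]\le3\mu_T$, so $\mathbb E[W_i^2\mid\mathcal F_{i-2}]\le12T\mu_T$. With $\vartheta=\eta/(24T)$, the inequality $e^{-y}\le1-y+y^2$ for $|y|\le1$ yields
$$\mathbb E[e^{-\vartheta W_i}\mid\mathcal F_{i-2}]\le1 .$$

Apply Markov's inequality to each run of consecutive even indices, and to each run of consecutive odd indices, with $i\ge2$. Outside an event of probability $Cn^2e^{-\vartheta K/4}$, every sum of consecutive $W_i$, $i\ge2$, is at least $-K/2$. In both cases, $K/T\ge k/r$ for large $n$.

**Step 3: removing the truncation.** Suppose that the box is clean and that the exceptional events of Steps 1 and 2 do not occur.

In Case 2, (3.6) gives $\hat Y_i\ge c_0\hat X_i-T$. Hence
$$
\hat Y_i\ge\tau(\hat Y_i)+c_0(\hat X_i-2T/c_0)^+,\qquad\text{and so}\qquad \hat Y_i-c_1\hat X_i-\gamma r\ge W_i .
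$$
In Case 1, $|\hat Y_i|\le\hat X_i$ gives
$$\hat Y_i-c_1\hat X_i-\gamma r\ge W_i-2(\hat X_i-T)^+ .$$
By cleanness, these error terms total at most $2kh$.

An interval $(x,y]$ consists of full blocks with $i\ge2$ and at most $3r$ other indices. In Case 1, those other indices contribute at least $-2kh-O(1)$ to $\sum(Y_j-\gamma-c_1X_j)$. In Case 2, they contribute at least $-O(kh)=-o(K)$, by (3.6). Thus
$$\sum_{x<j\le y}Y_j\ge\Lambda(x,y)-K,$$
which is the first inequality in (3.4). ∎

**Lemma 3.3.** *Almost surely, the following hold for all large $n$.*

1. *Every box is clean, and every window in $(0,n]$ contains a long index.*
2. *If $0\le x<y\le n$ and $y-x\ge\varepsilon n$, then $c_1(S_y-S_x)\ge20K$. In Case 2, moreover, $K=o(S_y-S_x)$ uniformly for $y-x\ge\varepsilon n/2$.*
3. *The function $U(E)=\big(\sum_{x=0}^n\|\mathbf u_x(E)\|^2\big)^{1/2}$ satisfies $\int_IU^2\,d\rho\le e^K$.*

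*Proof.* (1) In Case 1, cleanness follows from the strong law. In Case 2, it fails with probability
$$O(nk\,n^{-6/5}+k\,n^{-3/5})=O(n^{-1/30}),$$
which is summable over powers of two. Some window lacks a long index with probability at most $n2^{-k}$.

(2) In Case 1, use $X_j\ge1$ and $K\le20\varepsilon^2n$. In Case 2, Chernoff's bound shows that eventually every interval of length $\varepsilon n/2$ contains at least $\varepsilon n^{2/5}/4$ indices with $X_j\ge h$. Now use $7/20<2/5$.

(3) Every site is an endpoint of a low window, and that window contains a long index. So (2.2) gives $\int_I\|\mathbf u_x\|^2d\rho\le Ce^{4kh}$. Sum over $x$. ∎

The Borel–Cantelli lemma and Proposition 3.2, applied to the box $[0,n]$, have the following consequence. For each **fixed** $E\in I$, almost surely
$$
\|\mathbf u_x(E)\|\ge e^{\gamma x}\quad\text{for all large }x. \tag{3.7}
$$

### 3.3. Dynamical Localization

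**Theorem 3.4.** *Assume $\mathbb E\log^+\hat\ell_1<\infty$ in Case 1, and $\mathbb E(\log^+\hat\ell_1)^6<\infty$ in Case 2. Then almost surely $H$ has pure point spectrum in $I$, and*
$$\lim_{x\to\infty} x^{-1}\log\|\chi_{>x}u_E\|=-L(E)$$
*for every eigenvalue $E$ in the interior of $I$. Moreover, for $\gamma<\inf_IL$ and $\delta>0$, there is an almost surely finite $C$ with*
$$
\sup_{|g|\le1}\|\chi_xg(H)\chi_I(H)\chi_y\|\le Ce^{\delta y}e^{-\gamma|x-y|}\quad\text{for all }x,y. \tag{3.8}
$$

*Proof.* **Step 1: elimination of double resonances.** Call $E\in I$ *resonant* for a box $[\alpha,\beta]$ if, at some site $x$ of the box,
$$
\|\boldsymbol\psi^-_x\|_\infty\le e^{\Lambda(\alpha,x)-3K},\quad\text{or}\quad\|\boldsymbol\psi^+_x\|_\infty\le e^{\Lambda(x,\beta)-3K},\quad\text{or}\quad s_x\le e^{-2K}.
$$
By (3.4) and (3.5), $E$ is not resonant for an $E$-good box.

By Lemma 2.1, the resonant set is a union of at most $Cn\sum_{\alpha<j\le\beta}(1+\hat\ell_j)$ closed intervals. Call the box *tame* if it is clean and this number is at most $e^{c_2k/2}$. The moment assumption gives $\max_{j\le n}\log^+\hat\ell_j=o(k)$ almost surely, so eventually all boxes are tame.

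For a cut point $0<\zeta<n$, the boxes $[0,\zeta]$ and $[\zeta,n]$ are independent. If their resonant sets meet, then the left endpoint of a component of one lies in the other. Condition on the box that supplies this endpoint, and apply Proposition 3.2 to the other box. The probability that both boxes are tame and their resonant sets meet is then at most $2e^{-c_2k/2}$.

Hence almost surely, for large $n$ and all such $\zeta$, no $E\in I$ is resonant for both boxes.

**Step 2: a bound on products.** Suppose $E$ is not resonant for $[\alpha,\beta]$, and expand a solution $f$ in the basis $\psi^\pm$. Evaluating $\det(\mathbf f,\boldsymbol\psi^-)$ at $\alpha$ and $\det(\mathbf f,\boldsymbol\psi^+)$ at $\beta$ gives
$$
\|\mathbf f_x\|\le e^{5K}\big(e^{-\Lambda(\alpha,x)}\|\mathbf f_\alpha\|+e^{-\Lambda(x,\beta)}\|\mathbf f_\beta\|\big). \tag{3.9}
$$
The first term is absent when $f$ is a multiple of $\psi^-$.

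Let $E\in I$ and $0\le y<x\le n/4$, with $x-y\ge3\varepsilon n$. Let $\zeta$ be the largest cut point in $(y,x]$ such that $E$ is not resonant for $[0,\zeta]$; if there is none, put $\zeta=y$. Let $\zeta'$ be the smaller of $x$ and the first cut point after $\zeta$. If $\zeta'<x$, then $E$ is resonant for $[0,\zeta']$, and hence not for $[\zeta',n]$. In all cases,
$$
\|\mathbf u_y\|\le e^{5K}Ue^{-\Lambda(y,\zeta)},\qquad\|\mathbf u_x\|\le e^{5K}U\big(e^{-\Lambda(\zeta',x)}+e^{-\Lambda(x,n)}\big).
$$

Since $\zeta'-\zeta\le\varepsilon n$, one of $(y,\zeta]$ and $(\zeta',x]$ has length at least $\varepsilon n$. By Lemma 3.3(2), both $\Lambda(y,\zeta)+\Lambda(\zeta',x)$ and $\Lambda(x,n)$ are at least $\gamma(x-y-\varepsilon n)+20K$. Multiplying the two bounds and using Lemma 3.3(3), we obtain
$$
\int_I\|\mathbf u_x\|\,\|\mathbf u_y\|\,d\rho\le e^{-\gamma(x-y-\varepsilon n)}. \tag{3.10}
$$

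**Step 3: dynamics.** Given $y<x$, choose $n$ with $n/8<x\le n/4$. The norm in (3.8) is at most $1$, and also at most $\int_I\|\chi_xu_E\|\|\chi_yu_E\|\,d\rho$. Use the first bound if $x-y<3\varepsilon n+1$. Otherwise use the second, together with (2.4), (3.10), and $\max_{j\le n}\hat\ell_j\le e^{o(n)}$. In both cases the norm is at most
$$Ce^{32\gamma\varepsilon x}e^{-\gamma(x-y)}.$$
Since $\varepsilon$ is arbitrarily small and $\gamma<\inf_IL$ is arbitrary, (3.8) follows. The case $x<y$ follows by taking adjoints.

**Step 4: eigenfunctions.** Taking $y=0$ in (3.10) shows that, for $\rho$-almost every $E\in I$,
$$\limsup_{x\to\infty} x^{-1}\log\|\mathbf u_x\|\le-\inf_IL .$$
By (2.4), these energies are eigenvalues, so $\rho|_I$ is pure point. Every eigenvalue is an atom of $\rho$, so the decay bound holds for every eigenfunction. In Case 2, $L\equiv\infty$ on $I$ by (2.3), and we are done.

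In Case 1, $L$ is continuous on $I$ by the Furstenberg–Kifer theorem [FK, Theorem B]. It applies because $A_1(E)$ has no invariant direction and $\log\|A_1(E)\|\le X_1\in L^1$. Applying the decay bound on all subintervals with rational endpoints gives the upper bound $-L(E)$.

For the lower bound we argue as in [CS]. The strong law gives, for each $N$ and each rational subinterval $I'$,
$$
\limsup_{j\to\infty}\sup_{E\in I'}\tfrac1j\log\|M_{0,j}(E)\|\le\tfrac1N\mathbb E\sup_{E\in I'}\log\|M_{0,N}(E)\| .
$$
Shrinking $I'$ and then letting $N\to\infty$ shows that $\limsup_j j^{-1}\log\|M_{0,j}(E)\|\le L(E)$, for all interior $E$ simultaneously. If $j$ is the first long index after $x$, then $j/x\to1$, and (2.1) gives $\|\chi_{>x}u_E\|\ge c\|M_{0,j-1}\|^{-1}$. ∎

### 3.4. Very Long Edges

When the lengths are very large, a box has too many eigenvalues for the union bound in Step 1 above. We weight the energies by the spectral measure instead.

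**Theorem 3.5.** *Let $I\subset(0,\infty)$, $\mathbb EX_1=\infty$, and $\mathcal J<\infty$. Almost surely, $H$ has pure point spectrum in the interior of $I$, and there every eigenfunction satisfies $x^{-1}\log\|\chi_{>x}u_E\|\to-\infty$.*

*Proof.* We are in Case 2, and $\gamma$ may be arbitrarily large. Let $\phi(y)=y/\mathbb E\min\{X_1,y\}$. This function is nondecreasing, satisfies $\phi(2y)\le2\phi(y)$, and is comparable to $y/\mathfrak m(y)$. Erickson's inequality [Eri, Lemma 1] states that
$$\phi(y)\le\sum_{j\ge0}\mathbb P(S_j\le y)\le2\phi(y).$$
By Cauchy condensation, for a positive random variable $\xi$ independent of $(S_j)$ and any $\delta>0$,
$$
\sum_{\alpha=2,4,8,\dots}\alpha\,\mathbb P(\xi\ge\delta S_\alpha)<\infty\iff\mathbb E\phi(\xi)<\infty. \tag{3.11}
$$

For $\alpha$ a power of two, put $\sigma_\alpha=S_\alpha-S_{\alpha/2}\ge\alpha/2$ and $\varrho_\alpha=e^{-c_1\sigma_\alpha/8}$. We say that $E$ is *resolved at $\alpha$* if $\varrho_\alpha G_\alpha(E)\ge1$.

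**Step 1: the lengths are negligible.** For each $j$, the sum $\sigma_\alpha$ has at least $\alpha/4$ terms independent of $\ell_j$. So, with an independent copy $\lambda'$ of $\lambda$,
$$
\mathbb P\Big(\max_{j\le N\alpha}\log(2+\ell_j)\ge\delta\sigma_\alpha\Big)\le N\alpha\,\mathbb P(\lambda'\ge\delta S_{\alpha/4}).
$$
This is summable by (3.11). Hence, for each fixed $N$, almost surely
$$
\log(N\alpha+t_{N\alpha})=o(\sigma_\alpha). \tag{3.12}
$$

**Step 2: at infinitely many $\alpha$, every $E\in I$ is resolved.** We first check that $\mathbb E\phi(X_1)=\infty$. Write $p(y)=\mathbb P(X_1>y)$ and $Q(y)=\int_0^yp$, so that $\phi=y/Q$ and $\phi'=(1-\phi p)/Q$. If $\mathbb E\phi(X_1)$ were finite, then $\phi p\to0$ and $\int^\infty p\phi'<\infty$. This gives $\int^\infty(\log Q)'<\infty$, contradicting $\mathbb EX_1=\infty$.

Let $\mathcal E_\alpha$ be the event that $\alpha/2+1$ and $\alpha$ are long, and that some $j$ strictly between them satisfies $c_0X_j\ge4(\sigma_\alpha-X_j)$. Such a $j$ is unique. Choose $x_0$ with $\mathbb P(\ell_1\ge\ell_0,\,X_1\le x_0)\ge1/4$, and restrict the two end indices to this event. Since $2x_0+S_{\alpha/2-3}\le S_\alpha$ for large $\alpha$, we find
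$$\mathbb P(\mathcal E_\alpha)\ge c\,\alpha\,\mathbb P(X'\ge4S_\alpha/c_0),$$
where $X'$ is an independent copy of $X_1$.

The events $\mathcal E_\alpha$ are independent, so by (3.11) infinitely many occur. On $\mathcal E_\alpha$, (2.3) gives
$$\log\|M_{\alpha/2,\alpha-1}(E)\|\ge\tfrac35c_0\sigma_\alpha-C_0\quad\text{for all }E\in I .$$
Lemma 2.2(1) proves the claim.

**Step 3: most resolved energies are close to good ones.** From now on, $\alpha=\varepsilon n$ and $\varrho=\varrho_\alpha$. Define
$$\mathcal R_n=\{E\in I:[\alpha,n]\text{ is clean and not }E\text{-good}\}.$$
Let $\mathcal Z_n$ be the set of energies $E$ that are resolved at $\alpha$ and satisfy $[E-\varrho,E+\varrho]\subset\mathcal R_n$.

If $E'$ is within $\varrho$ of $\mathcal Z_n$, then Lemma 2.2(2) and Harnack's inequality give $\operatorname{Im}m(E'+i\varrho)\le C\operatorname{Im}m_\alpha(E'+i\varrho)$. Integrating the Poisson kernel over this neighborhood of $\mathcal Z_n$, we get
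$$
\rho(\mathcal Z_n)\le C\int_{\mathcal R_n}\operatorname{Im}m_\alpha(E'+i\varrho)\,dE' .
$$

The quantities $m_\alpha$ and $\varrho$ depend only on $\omega_1,\dots,\omega_\alpha$, and $\mathcal R_n$ is independent of these. Moreover,
$$\int_I\operatorname{Im}m_\alpha(E'+i\varrho)\,dE'\le C\operatorname{Im}m_\alpha(i)\le C(\ell_1),$$
because $m_\alpha(i)$ lies in the Weyl disk of the first edge. By Proposition 3.2, our bound on $\rho(\mathcal Z_n)$ has conditional expectation at most $C(\ell_1)e^{-c_2k}$ given $\omega_1$.

Thus almost surely $\sum_n\rho(\mathcal Z_n)<\infty$. Also $\rho\{E\in I:U>e^K\}\le e^{-K}$, by Lemma 3.3(3). So $\rho$-almost every $E$ in the interior of $I$ satisfies
$$
E\notin\mathcal Z_n\quad\text{and}\quad U(E)\le e^K\qquad\text{for all large }n. \tag{3.13}
$$

**Step 4: perturbing the energy.** Suppose $E$ satisfies (3.13), $n$ is large, and $E$ is resolved at $\alpha$. Then $[\alpha,n]$ is $E'$-good for some $E'\in I$ with $|E-E'|\le\varrho$. Since $I\subset(0,\infty)$, we may write
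$$A_j(E)=A_j(E')(1+\Delta_j),\qquad\|\Delta_j\|\le C(1+\ell_j)\varrho .$$
By (3.12) and Lemma 3.3(2), $e^{3K}\sum_{j\le n}\|\Delta_j\|\le1/2$.

In the next display, all transfer matrices and $\psi^\pm$ are taken at $E'$. Let $\Pi_x^\pm$ be the projection onto $\boldsymbol\psi_x^\pm$ along $\boldsymbol\psi_x^\mp$; its norm is $1/s_x\le e^K$. Every solution $f$ at $E$ satisfies
$$
\mathbf f_x=M_{\alpha,x}\Pi^+_\alpha\mathbf f_\alpha+M_{x,n}^{-1}\Pi^-_n\mathbf f_n+\sum_{\alpha\le j<x}M_{j,x}\Pi^+_j\Delta_{j+1}\mathbf f_j-\sum_{x\le j<n}M_{x,j}^{-1}\Pi_j^-\Delta_{j+1}\mathbf f_j .
$$
By (3.4) and (3.5),
$$\|M_{j,x}\Pi_j^+\|\le e^{3K-\Lambda(j,x)},\qquad\|M_{x,j}^{-1}\Pi_j^-\|\le e^{3K-\Lambda(x,j)}.$$
Also $\Pi_n^-e_2=0$. For $f\ne0$, set
$$w_x=e^{-\Lambda(\alpha,x)}\|\mathbf f_\alpha\|+e^{-\Lambda(x,n)}|f(t_n^+)| .$$
Since $\Lambda$ is additive, $B=\max_x\|\mathbf f_x\|/w_x$ obeys $B\le e^{3K}+B/2$. Therefore
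$$
\|\mathbf f_x\|\le2e^{3K}w_x,\qquad\alpha\le x\le n. \tag{3.14}
$$

**Step 5: induction.** Apply (3.14) with $f(t_n^+)=0$ and $x=2\alpha$. This gives $\|M_{\alpha,2\alpha}(E)\|\ge\frac12e^{c_1\sigma_{2\alpha}-3K}$. The windows $(\alpha,\alpha+k]$ and $(2\alpha-k,2\alpha]$ are low and contain long indices. By Lemma 2.2(1),
$$\log G_{2\alpha}(E)\ge c_1\sigma_{2\alpha}-O(K),$$
so $E$ is resolved at $2\alpha$. Step 2 starts the induction, and hence (3.14) holds for all large $n$.

Now take $f=u_E$ and $n/4\le x\le n/2$. By (3.13),
$$
\|\mathbf u_x\|\le2e^{4K}e^{-\gamma n/8}\big(e^{-c_1\sigma_{2\alpha}}+e^{-c_1\sigma_n}\big).
$$
Together with (2.4), (3.12), and Lemma 3.3(2), this gives $\|\chi_xu_E\|\le e^{-\gamma x/4}$ for all large $x$. So $\rho$-almost every $E$ in the interior of $I$ is an eigenvalue. Each eigenvalue is an atom and $\gamma$ is arbitrary, which proves the theorem. ∎

### 3.5. Singular Continuous Spectrum

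**Theorem 3.6.** *If $\mathcal J=\infty$, then almost surely $[0,\infty)\subset\sigma(H)$, and the spectrum is purely singular continuous in $(0,\infty)$.*

*Proof.* The lengths are unbounded, so plane waves cut off inside long edges form Weyl sequences at every $E\ge0$.

Let $I\subset(0,\infty)$ be any compact interval, possibly meeting $\mathfrak D$. We use the following case of [GM, Theorem 2.1]. For i.i.d. pairs $(X_j,\ell_j)$ of positive random variables, the series $\sum_j\ell_je^{-2S_{j-1}}$ diverges almost surely if $\mathbb E\phi(\lambda)=\infty$, where $\phi(y)=y/\mathbb E\min\{X_1,y\}$. This condition is equivalent to $\mathcal J=\infty$.

The indices that are not long contribute a convergent subseries. For long $j$ and all $E\in I$,
$$\|\chi_ju_E\|^2\ge c\,\ell_j\|\mathbf u_{j-1}\|^2\ge c\,\ell_je^{-2S_{j-1}}.$$
Hence $I$ contains no eigenvalue.

By (2.2), $\rho$-almost every $E\in I$ satisfies $\|\mathbf u_{j-1}\|\le j$ for all large long $j$. By (3.7) and Fubini's theorem, almost surely the set of such $E$ has Lebesgue measure zero. So $\rho|_I$ is singular. ∎

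## 4. Localization on Random Metric Trees

*Proof of Theorem 1.2.* Each $H^{(i)}$ is a translate of a copy of $H$ in law. So the results of Section 3 hold almost surely for all $i$ and all compact intervals with rational endpoints to which they apply.

Theorem 3.4 always applies to intervals in $(-\infty,0)\setminus\mathfrak D$. If $0\notin\mathfrak D$, then $\ell_1$ is bounded, and it also applies near $0$.

Now consider intervals in $(0,\infty)\setminus\mathfrak D$, and suppose $\mathcal J<\infty$. If $\mathbb E\log(b_1+|q_1|)<\infty$, then $\mathfrak m$ is bounded, so $\mathbb E\lambda<\infty$ and Theorem 3.4 applies. Otherwise Theorem 3.5 applies. The countable set $\mathfrak D$ carries no continuous spectrum. With Theorem 3.6 and the direct sum decomposition, this proves (1) and (2).

For (3), it suffices to show that almost surely no $E\notin\mathfrak D$ is an eigenvalue of both $H^{(i)}$ and $H^{(j)}$ with $i<j$. The solution that is square integrable at infinity is unique up to a scalar, so it would vanish at both $t_i$ and $t_j$. Then $E$ would be a Dirichlet eigenvalue on $(t_i,t_j)$. These eigenvalues form a countable set independent of $H^{(j)}$. By (3.7) and (2.1), a fixed $E\notin\mathfrak D$ is almost surely not an eigenvalue of $H^{(j)}$.

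Thus each eigenfunction of $\mathbb H$ with eigenvalue outside $\mathfrak D$ is a finite orthogonal sum of multiples of one half-line eigenfunction, and has the same decay rate. ∎

*Proof of Theorem 1.3.* Each of (a), (b), and (c) implies the hypothesis of Theorem 3.4. The projection $\chi_y$ annihilates all summands $H^{(i)}$ with $i\ge y$. So the norm in (1.1) is the maximum of finitely many half-line norms, and (3.8) applies to each of them. In cases (a) and (b), $t_x\le e^{o(x)}$ almost surely. Summing (1.1) against $t_x^p$ gives the moment bound. ∎

# Part 2. Discrete Trees

## 5. Jacobi Matrices and Random Discrete Trees

For a solution of $Ju=Eu$, put $\mathbf u_j=(u_{j+1},a_ju_j)^\top$. Then $\mathbf u_j=A_j(E)\mathbf u_{j-1}$, where
$$
A_j(E)=\frac1{a_j}\begin{pmatrix}E-V_j&-1\\a_j^2&0\end{pmatrix}=A_j(0)\begin{pmatrix}1&0\\-E&1\end{pmatrix}.
$$
Let $\mathcal D$ be the set of $E$ for which these matrices have an almost surely invariant probability measure on $\mathbb{RP}^1$.

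**Lemma 5.1.** *The set $\mathcal D$ has at most one point, and it is empty if $a_j$ is constant.*

*Proof.* Take distinct points $(a,V)$ and $(a',V')$ in the support, with matrices $A$ and $A'$. On the projective line,
$$Az=\frac{E-V-1/z}{a^2},\qquad A'A^{-1}z=\frac{a^2z+V-V'}{a'^2}.$$
The second map is affine, increasing, and not the identity. So the support $\mathcal S$ of an invariant measure consists of its fixed points. These are $\infty$ and, only if $a\ne a'$, one finite point $z_*$ that does not depend on $E$.

If $\infty\in\mathcal S$, then $A^{-1}\infty=0$ and $A\infty=(E-V)/a^2$ lie in $\mathcal S$. This forces $z_*=0$ and $E=V$. Otherwise $Az_*=z_*$, which forces $z_*\neq0$ and $E=V+a^2z_*+1/z_*$. ∎

*Proof of Theorem 1.4.* Fix a compact interval $I\subset\mathbb R\setminus\mathcal D$. We supply the model-dependent inputs to Sections 3.1–3.3.

- The factorization of $A_j(E)$ gives (2.3) with $X_j=C_I(1+\log\|A_j(0)\|)$.
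- Call $j$ long if $a_j\le a_*$, where $\mathbb P(a_j\le a_*)\ge1/2$. There are infinitely many long indices in each direction, so $J$ is self-adjoint by Carleman's criterion.
- For long $j$, we have $\|\mathbf u_j\|^2\le(1+a_*^2)(|u_j|^2+|u_{j+1}|^2)$. Together with $\int|u_j|^2d\rho=1$, this replaces (2.1) and (2.2).
- The bound $|u_{j+1}|\le\|\mathbf u_j\|$ replaces (2.4), with $\hat\ell_j=1$.
- The conditions defining resonance are polynomial inequalities of degree $O(n)$ in $E$. This replaces Lemma 2.1.

*The half-line.* Condition on the parameters at site $0$, which may therefore be arbitrary. For boxes starting at $0$, take $\boldsymbol\psi_0^-=\mathbf u_0/\|\mathbf u_0\|$, where $\mathbf u_0=((E-V_0)/a_0,\,a_0)^\top$. The proof of Proposition 3.2 applies to any nonrandom initial unit vector. The proof of Theorem 3.4 now gives all the assertions, with no moment hypothesis since $\hat\ell_j=1$.

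*The whole line.* Use the eigenfunction expansion
$$
\langle\delta_x,g(J)\delta_y\rangle=\sum_{i=1}^2\int g(E)\,u_x^{(i)}(E)\,u_y^{(i)}(E)\,d\rho(E),
$$
in which each $u^{(i)}$ is a real solution, possibly zero. Replace $[0,n]$ by $[-n,n]$, including in the definition of $U$, and compare the boxes $[-n,\zeta]$ and $[\zeta,n]$.

In Step 2 of Theorem 3.4, take $-n/4\le y<x\le n/4$. Both terms of (3.9) are now present in the left box, so the bound on $\|\mathbf u_y\|$ gains the term $e^{5K}Ue^{-\Lambda(-n,y)}$. Since $\Lambda(-n,y)\ge\gamma(x-y)+20K$, estimate (3.10) still holds for each $u^{(i)}$. Steps 3 and 4 then apply in both directions, with $n/8<\max\{|x|,|y|\}\le n/4$.

*The trees.* By Breuer's decomposition [Br], in the form of [DFS, Theorem 5.6], $\mathbb A$ and $\mathbb S$ are direct sums of half-line Jacobi matrices, finitely many of which start in each generation. The decomposition uses a finitely supported basis, respects generations, and needs no bounds on the parameters.

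Up to a sign gauge and the diagonal entry at the root, the coefficients are
$$(a_j,V_j)=(p_j\sqrt{b_j},\,0)\ \text{ for }\mathbb A,\qquad(a_j,V_j)=(\sqrt{b_j},\,(b_j+1)q_j)\ \text{ for }\mathbb S .$$
Both laws are nondegenerate, and the entry at the root is covered by the conditioning above. The arguments of Section 4 transfer the half-line results to the trees. ∎
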